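\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\cl}[1]{\ensuremath{\mathtt{#1}}}
\newcommand{\PT}{\cl{P}}
\newcommand{\NP}{\cl{NP}}
\newcommand{\PP}{\cl{PP}}
\newcommand{\PH}{\cl{PH}}
\newcommand{\CH}{\cl{CH}}
\newcommand{\SP}{\cl{\#P}}
\newcommand{\PSPACE}{\cl{PSPACE}}
\newcommand{\BPPPP}{\ensuremath{\cl{BPP}^{\PP}}}
\newcommand{\PNPPP}{\ensuremath{\PT^{\NP^{\PP}}}}
\newcommand{\SA}{\textsc{Stochastic Arrival}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ord}{Ord}
\DeclareMathOperator{\prob}{Prob}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\win}{win}
\DeclareMathOperator{\lose}{lose}
\DeclareMathOperator{\Out}{Out}
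\DeclareMathOperator{\In}{In}

\title{Stochastic Arrival Is No Harder Than Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\SA{} asks whether a token that moves through random and switching vertices reaches a target with probability above a given threshold. The problem was known to be \PP-hard and in \PSPACE. We prove that it lies in \BPPPP, so it is equivalent to counting under randomised Turing reductions. We write the probability as a sum over switching flows, and then find the sign of an exponentially long integer with one level of counting. The same upper bound holds for the cost problem for Markov chains and for \textsc{BitSLP}, where it again matches the known lower bounds. It also holds for \textsc{PosSLP} and the sum of square roots problem, improving the bound $\PH^{\PP^{\PP}}$.
\end{abstract}

\section{Introduction}

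A \emph{stochastic switching system} is a directed graph with two kinds of vertices, through which a single token moves. A \emph{random} vertex draws the next edge from a fixed distribution. A \emph{switching} vertex uses its outgoing edges in a fixed cyclic order. Such a system is a Markov chain in which some decisions are handed to round-robin schedulers. Since the position of every scheduler is part of the state, the chain has exponentially many states.

With only one kind of vertex, reachability can be decided in polynomial time. For random vertices this is linear algebra. For switching vertices it is the \textsc{Arrival} problem of Dohrau et al.~\cite{DGKMW17}, for which Fan and Kim~\cite{FK26} recently gave a polynomial-time algorithm. Webster~\cite{Web22} introduced the combined model. He proved that comparing the probability of reaching the target with a threshold is \PP-hard and in \PSPACE, and left the gap between these bounds open. So the question is: \emph{do coins and switches together have the power of polynomial space, or only the power of counting?}

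\paragraph{Our contribution.}
We show that they have only the power of counting. The threshold problem, which we call \SA, can be solved in randomised polynomial time with a \PP{} oracle. It is therefore equivalent to \PP, and to \SP, under randomised polynomial-time Turing reductions. It is not \PSPACE-hard unless $\PSPACE=\BPPPP$, in which case the counting hierarchy \CH{} collapses to its second level. The upper bound holds even if the switching orders are written succinctly.

Our algorithm uses randomness only to choose one prime. We do not know how to avoid this, and our deterministic bound is \PNPPP. We also show that the problem is hard for $\PT^{\NP}$ under many-one reductions, so it is not in \PP{} itself unless $\PT^{\NP}\subseteq\PP$.

The proof has two steps. The first builds on the \emph{controlled switching flows} that Fearnley, Gairing, Mnich, and Savani~\cite{FGMS21} used to put one-player switching games in \NP. Their insight is that it only matters how often the player takes each edge, and not in which order. We put chance in the role of the player and count the orders. This expresses the probability as a sum of coefficients of polynomials that have small arithmetic circuits.

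The sum has exponentially many bits, and exponentially many of the leading bits may cancel against the threshold. The second step shows that a \PP{} oracle nevertheless suffices to find the sign, or any given bit, of such a sum. This step does not involve switching, and it improves the upper bounds for several older problems. Table~\ref{tab} lists them, along with the best earlier bounds that we know of.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{llll}
\toprule
 & \textbf{Hard for} & \textbf{Earlier upper bound} & \textbf{New upper bound}\\
\midrule
\SA & \PP{} \cite{Web22} & \PSPACE{} \cite{Web22} & \BPPPP{} (Thm.~\ref{thm:main})\\
Cost problem & \PP{} \cite{HK15} & \CH{} \cite{HKL17} & \BPPPP{} (Thm.~\ref{thm:cost})\\
\textsc{BitSLP} & \SP{} \cite{ABKM09} & $\PH^{\PP^{\PP^{\PP}}}$ \cite{ABD14} & \BPPPP{} (Thm.~\ref{thm:slp})\\
\textsc{PosSLP} & & $\PH^{\PP^{\PP}}$ \cite{ABKM09} & \BPPPP{} (Thm.~\ref{thm:slp})\\
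Sum of square roots & & $\PH^{\PP^{\PP}}$ \cite{ABKM09} & \BPPPP{} (Thm.~\ref{thm:slp})\\
\bottomrule
\end{tabular}
\caption{Old and new bounds. Hardness is under Turing reductions. The first three rows are now tight up to randomised Turing reductions.}
\label{tab}
\end{table}

\paragraph{Related work.}
Switching flows are due to Dohrau et al.~\cite{DGKMW17}. G\"artner et al.~\cite{GHHKMS18} recognised the flows that come from real runs by looking at the last edge used at each vertex, and Fearnley et al.~\cite{FGMS21} extended this test to general and succinct switching orders. Counting walks by their last exits goes back to the BEST theorem~\cite{AB51}. The work closest to our first step is that of Haase, Kiefer, and Lohrey~\cite{HKL17}, who used the BEST theorem to put the cost problem in \CH.

The work closest to our second step is that of Allender et al.~\cite{ABKM09,ABD14}, which builds on the division circuits of Hesse, Allender, and Barrington~\cite{HAB02}. They locate a huge integer by adding up, modulo $1$, small fractions obtained from its residues. We do this too, as does the digit extraction method of Bailey, Borwein, and Plouffe~\cite{BBP97}. In the Chinese remainder approach, the numerators of the fractions need their own level of counting. Our new ingredient is a choice of fractions for which the two levels merge.

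We use several other known tools. Approximating constants by integer polynomials is classical~\cite{Fer80}, as is the fact that the integral of an integer polynomial is a sum of fractions with small denominators~\cite{Nai82}. Testing a huge integer for zero with a random prime is due to Sch\"onhage~\cite{Sch79}. Coefficients of arithmetic circuits modulo a prime were studied by Koiran and Perifel~\cite{KP07} and by Kayal and Saha~\cite{KS12}. Testing whether such a coefficient is \emph{zero} over the integers is known to be in $\cl{coRP}^{\PP}$~\cite{FMM15}, but that test does not reveal the sign.

\paragraph{Outline of the paper.}
Section~\ref{sec:prelim} defines stochastic switching systems and coefficient sums. Section~\ref{sec:flows} turns probabilities into coefficient sums, and Section~\ref{sec:sums} computes the signs and bits of these sums. Section~\ref{sec:arrival} gives the upper and lower bounds for \SA. Section~\ref{sec:other} treats the other problems in the table, and Section~\ref{sec:fw} lists some open questions.

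\section{Preliminaries}
\label{sec:prelim}

A \emph{stochastic switching system} consists of a finite directed graph $(V,E)$, a start vertex $s$, and a target vertex $t$. Loops and parallel edges are allowed. Each vertex has one of three types.
\begin{itemize}
\item A \emph{sink} has no outgoing edges. The target is a sink.
\item At a \emph{random} vertex, each outgoing edge $e$ has a rational probability $\prob(e)>0$, written in binary, and these probabilities sum to $1$.
\item A \emph{switching} vertex $v$ has a non-empty sequence $\ord(v)$ of outgoing edges, in which every outgoing edge occurs at least once.
\end{itemize}
A \emph{play} starts with the token at $s$. The token leaves a random vertex along an edge drawn independently according to $\prob$. Its $i$th departure from a switching vertex $v$ uses the $i$th entry of the periodic sequence $\ord(v)^\omega$. The play ends when it reaches a sink. It is \emph{winning} if this sink is $t$, and \emph{losing} if it is another sink. The \emph{value} $\val$ is the probability of a winning play. A \emph{state} consists of the current vertex and the current position in each $\ord(v)$.

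Given a system and a rational $\theta\in[0,1]$, \SA{} asks whether $\val>\theta$. Turning every vertex that has no path to $t$ into a sink does not change the value. So we assume that every vertex other than a sink has a path to $t$, and that $s$ is not a sink.

As in~\cite{FGMS21}, a system is \emph{explicit} if each $\ord(v)$ is written out in full. It is \emph{succinct} if each run of equal entries is given by an edge and a length in binary.

\paragraph{Counting classes.}
We write \BPPPP{} for bounded-error randomised polynomial time with a \PP{} oracle, or equivalently with a \SP{} oracle. Toda~\cite{Tod91} proved that $\PP^{\PH}\subseteq\PT^{\PP}$. We use this in the following form.

\begin{lem}[Toda~\cite{Tod91}]
\label{lem:toda}
Let $r$ be a polynomial, and let $g(I,y)$ be a non-negative integer that is computable in polynomial time with an \NP{} oracle. Then $\sum_{y\in\{0,1\}^{r(|I|)}}g(I,y)$ is computable in polynomial time with a \PP{} oracle.
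\end{lem}

Indeed, the sum is a $\SP^{\NP}$ function, so it can be found by binary search with a $\PP^{\NP}$ oracle. When we sum over other objects of polynomial size, we give each object exactly one encoding $y$, and let all other strings contribute $0$. We also use the standard facts that primality of integers and irreducibility of polynomials over $\F_p$ can be tested in deterministic polynomial time.

\paragraph{Coefficient sums.}
An \emph{arithmetic circuit} computes an integer polynomial from variables and the constant $1$ using binary gates $+$, $-$, and $\times$. If it has $m$ gates, then the polynomial has degree at most $2^m$, and the absolute values of its coefficients sum to at most $2^{2^m}$. Constants and exponents given in binary can be built with linearly many gates. We write $[\mu]A$ for the coefficient of the monomial $\mu$ in the polynomial $A$.

\begin{defi}[Coefficient sum]
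An integer-valued function $S$ on strings is a \emph{coefficient sum} if
\[
S(I)=\sum_{y\in\{0,1\}^{r(|I|)}}[\mu_y]A_y,
\]
where $r$ is a polynomial, and a circuit for $A_y$ and the binary exponents of the monomial $\mu_y$ can be computed from $(I,y)$ in polynomial time.
\end{defi}

By the bound on coefficients, we can compute in polynomial time an integer $K\ge0$, in binary, such that $|S(I)|\le 2^K$.

\section{Counting plays with switching flows}
\label{sec:flows}

Fix a succinct system with $n$ vertices, and a threshold $\theta$. Let $b\ge2$ be an integer with polynomially many bits that is at least $|\ord(v)|$ for every switching vertex $v$, and is a multiple of the denominators of $\theta$ and of every $\prob(e)$.

\subsection{Bounding the length of plays}

Let $\win_T$ and $\lose_T$ be the probabilities that the play is won, respectively lost, within $T$ steps. We first show that an exponential $T$ is enough for an exact comparison. An exponential bound on the expected length of a play was given by Webster~\cite{Web22}. We include a proof that covers succinct systems.

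\begin{lem}
\label{lem:trunc}
We can compute in polynomial time an integer $T\ge1$, in binary, such that $\val>\theta$ if and only if $\win_T>\theta$, and $\val<\theta$ if and only if $\lose_T>1-\theta$.
\end{lem}

\begin{proof}
Start in any state, stop after a fixed number of steps, and let $N_v$ be the expected number of departures from $v$. Consider an edge $e$ from $v$ to $w$. If $v$ is random, then $e$ is used $\prob(e)N_v\ge N_v/b$ times in expectation. If $v$ is switching, then $e$ is used at least once in any $b$ consecutive departures, and so at least $N_v/b-1$ times in expectation. On the other hand, the expected number of arrivals at $w$ is at most $N_w+1$. Hence $N_v\le b(N_w+2)$, and so $N_v+1\le 3b(N_w+1)$.

Since $N_t=0$, following a shortest path to $t$ gives $N_v\le(3b)^n$. So the expected length of the play from any state is at most $n(3b)^n$. Put $H=2n(3b)^n$. Applying Markov's inequality to successive blocks of $H$ steps shows that the play lasts more than $kH$ steps with probability at most $2^{-k}$.

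There are at most $M=nb^n$ states. Since the play ends almost surely, the winning probabilities of the non-sink states are the unique solution of the usual linear system. After multiplication by $b$, this system has integer coefficients, and each row of its matrix has $\ell_1$-norm at most $2b$. By Cramer's rule, $\val$ has denominator at most $(2b)^M$. So either $\val=\theta$ or $|\val-\theta|\ge(2b)^{-M-1}$.

Take $k=2b(M+1)$ and $T=kH$. Both $\val-\win_T$ and $1-\val-\lose_T$ lie in $[0,2^{-k}]$, and $2^{-k}<(2b)^{-M-1}$. The claim follows.
\end{proof}

\subsection{Marked switching flows}

\paragraph{Overview.}
There can be doubly exponentially many plays of length at most $T$, but only exponentially many vectors of edge counts. So we group the plays by their edge counts. These counts form a controlled switching flow in the sense of~\cite{FGMS21}, with the random vertices treated as belonging to the player.

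For reachability it is harmless that a flow can contain circulations that the token never visits, but for counting it is not. Suppose, for example, that $s$ is random and has an edge to $t$, and that another random vertex has a loop. One unit on the edge and five units on the loop form a flow that describes no play. To exclude such flows we also record the last exit from every vertex. Once these are fixed, the earlier choices at each random vertex can be made in any order.

\paragraph{Flows and markings.}
For $F\colon E\to\mathbb N$, let $\Out(F,v)$ and $\In(F,v)$ be the sums of $F$ over the edges leaving and entering $v$. We call $F$ a \emph{flow to the sink $u$} if it satisfies the following conditions.
\begin{enumerate}
\item $\Out(F,v)-\In(F,v)$ is $1$ for $v=s$, is $-1$ for $v=u$, and is $0$ otherwise.
\item If $e$ leaves a switching vertex $v$, then $F(e)$ is the number of occurrences of $e$ in the first $\Out(F,v)$ entries of $\ord(v)^\omega$.
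\end{enumerate}
The \emph{size} of $F$ is $\sum_eF(e)$. A vertex $v$ is \emph{used} if $\Out(F,v)>0$. A \emph{marking} $L$ selects, at each used vertex $v$, an outgoing edge $L(v)$ with $F(L(v))>0$. If $v$ is switching, then $L(v)$ must be entry number $\Out(F,v)$ of $\ord(v)^\omega$. The marked flow $(F,L)$ is \emph{true} if the selected edges contain no directed cycle, where a loop counts as a cycle. All these conditions can be checked in polynomial time, even for succinct systems.

The \emph{profile} of a finite play is the pair $(F,L)$ in which $F$ counts the uses of each edge, and $L(v)$ is the last edge by which the play leaves $v$. A \emph{schedule} for a marked flow $(F,L)$ gives each used random vertex $v$ a word over its outgoing edges that contains each such edge $e$ exactly $F(e)$ times and ends with $L(v)$.

The next proof combines the marginal strategy argument of~\cite{FGMS21} with the last-exit test of~\cite{GHHKMS18,FGMS21}.

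\begin{lem}
\label{lem:bij}
The profile of a finite play is a true marked flow. For every true marked flow $(F,L)$, listing the choices made at each random vertex is a bijection from the plays with profile $(F,L)$ to the schedules for $(F,L)$.
\end{lem}

\begin{proof}
The profile of a play is clearly a marked flow. If $L(v)$ leads to a used vertex $w$, then the last departure from $w$ is strictly later than the last departure from $v$. So the profile is true. The choices at the random vertices form a schedule, and they determine the play. It remains to show that every schedule arises in this way.

Fix a schedule, and let $u$ be the sink of $F$. Give each switching vertex $v$ the word formed by the first $\Out(F,v)$ entries of $\ord(v)^\omega$, and give each unused vertex the empty word. Start at $s$, and always leave the current vertex along the first unread letter of its word. Stop when there is no such letter, say at the vertex $v$, and let $F'\le F$ count the edges taken. Let $\delta$ be $1$ if $v=s$, and $0$ otherwise. Then
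\[
\In(F,v)+\delta\;\ge\;\In(F',v)+\delta\;=\;\Out(F',v)+1\;=\;\Out(F,v)+1 .
\]
By the first flow condition, this forces $v=u$. So we have produced a complete play, and $F-F'$ has equal inflow and outflow at every vertex.

Let $U$ be the set of vertices that still have unread letters. If $w\in U$, then the last letter $L(w)$ is unread, so $F-F'$ is positive on $L(w)$. The head of $L(w)$ then has positive outflow under $F-F'$, and so it lies in $U$. If $U$ were non-empty, then following $L$ would give a cycle. Hence all letters were read, and the play has profile $(F,L)$ and the given schedule.
\end{proof}

\begin{thm}
\label{thm:sum}
With $T$ as in Lemma~\ref{lem:trunc}, the integers $b^T(\win_T-\theta)$ and $b^T(\lose_T-1+\theta)$ are coefficient sums, as functions of the system and the threshold.
\end{thm}

\begin{proof}
For each edge $e$ that leaves a random vertex, introduce a variable $z_e$ and the integer $a_e=b\prob(e)$. Let $E_v$ be the set of edges leaving $v$. Consider a true marked flow $(F,L)$ of size at most $T$. Let $R$ be its set of used random vertices, and let $\ell=\sum_{v\in R}\Out(F,v)$, so that $\ell\le T$. Define
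\[
A_{F,L}=b^{T-\ell}\prod_{v\in R}a_{L(v)}z_{L(v)}\Bigl(\sum_{e\in E_v}a_ez_e\Bigr)^{\Out(F,v)-1},
\qquad
\mu_{F}=\prod_{v\in R}\prod_{e\in E_v}z_e^{F(e)} .
\]
Repeated squaring gives a circuit for $A_{F,L}$ in polynomial time.

When the powers are expanded, the terms that contribute to $\mu_F$ correspond exactly to the schedules for $(F,L)$. Each contributes $b^T$ times the product of the probabilities of its letters. By Lemma~\ref{lem:bij}, $[\mu_F]A_{F,L}$ is therefore $b^T$ times the probability that the play has profile $(F,L)$.

A marked flow of size at most $T$ has polynomially many bits. Summing over the true ones with sink $t$ gives $b^T\win_T$, and summing over the remaining true ones gives $b^T\lose_T$. The integers $-\theta b^T$ and $-(1-\theta)b^T$ have small circuits, so each can be included as one more term, with the monomial $1$.
\end{proof}

\section{Signs and bits of coefficient sums}
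\label{sec:sums}

We cannot write down a coefficient sum, so we inspect it through short approximations.

\begin{defi}[Window]
Let $Z$, $j\ge0$, and $q\ge1$ be integers. A \emph{window} of $Z$ at position $j$ with modulus $q$ is a rational number $w$ such that $|Z/2^j-w-qm|\le 1/10$ for some integer $m$.
\end{defi}

We first compute windows, and then recover signs and bits from them.

\subsection{Computing windows}

\paragraph{Overview.}
We need $S/(2^jq)$ modulo $1$. The difficulty is that $2^j$ has exponentially many bits. So we replace $2^{-j}$ by the integral of an integer polynomial, which is a sum of fractions whose denominators have only polynomially many bits.

The numerators of these fractions are huge, and reducing one of them modulo its denominator is itself a counting problem. However, each numerator is \emph{congruent} to a long sum of easily computed terms. Since we work modulo $1$, we can use that sum without ever reducing it. All the summations then merge into one, which a \PP{} oracle can evaluate.

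\paragraph{Powers of one half as integrals.}
We multiply two polynomials. One is a probability density that is concentrated in the middle of $[0,1]$. The other is very close to $2^{-j}$ there.

\begin{lem}
\label{lem:integral}
Given $j,N\ge0$ in binary, we can build in polynomial time a circuit for a polynomial $\Lambda\in\Z[x]$ such that $\bigl|2^{-j}-\int_0^1\Lambda(x)\,dx\bigr|\le2^{-N}$.
\end{lem}

\begin{proof}
Let $k$ be least with $2^k\ge3(N+1)$. Put $g_0=h_0=x$, and
\[
g_{i+1}=3g_i^2-2g_i^3,\qquad h_{i+1}=2h_i(1-h_i),\qquad \Lambda=g_k'\,h_k^{\,j}.
\]
The derivatives satisfy $g_{i+1}'=6g_i(1-g_i)g_i'$, so $\Lambda$ has a circuit of polynomial size.

The map $g_1$ is an increasing bijection of $[0,1]$ with $g_1(1-x)=1-g_1(x)$, and hence so is its iterate $g_k$. Thus $g_k'$ is a probability density on $[0,1]$. On that interval we have $3g_{i+1}\le(3g_i)^2$. So the mass of the density outside $[1/4,3/4]$ is $2g_k(1/4)\le(3/4)^{2^k}$.

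Since $1-2h_{i+1}=(1-2h_i)^2$, we have $2h_k=1-(1-2x)^{2^k}$. So $0\le2^{-j}-h_k^j\le1$ on $[0,1]$. On $[1/4,3/4]$, Bernoulli's inequality gives $2^{-j}-h_k^j\le j2^{-j}2^{-2^k}\le2^{-2^k}$. Using $(3/4)^3<1/2$, we obtain
\[
0\le 2^{-j}-\int_0^1\Lambda=\int_0^1g_k'\cdot(2^{-j}-h_k^j)\le(3/4)^{2^k}+2^{-2^k}\le2^{-N}.\qedhere
\]
\end{proof}

\paragraph{Coefficients modulo a prime power.}
Over a finite field, a coefficient can be extracted by summing over roots of unity. Our denominators need not be prime, so we lift the roots of unity to a ring of prime power characteristic.

\begin{lem}
\label{lem:extract}
There is a polynomial-time algorithm with an \NP{} oracle that has the following behaviour. It is given a circuit for a polynomial $A$, a monomial $\mu$, a prime $p$ and a power $p^k>1$ in binary, and an index $a$ of polynomial length. It outputs an integer $c(a)\ge0$, and
\[
\sum_a c(a)\equiv[\mu]A\pmod{p^k}.
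\]
\end{lem}

\begin{proof}
Let $\nu$ be the number of variables that occur in the circuit or in $\mu$. Let $D\ge1$ be a bound, with polynomially many bits, on the degrees of $A$ and $\mu$. Let $f$ be least such that $Q=p^f$ exceeds $D+1$. Use the oracle to find the lexicographically first monic polynomial $\gamma$ of degree $f$, with coefficients in $\{0,\dots,p-1\}$, that is irreducible modulo $p$. Put
\[
\mathcal R=(\Z/p^k\Z)[X]/(\gamma).
\]
Arithmetic in $\mathcal R$ takes polynomial time. We have $\mathcal R/p\mathcal R=\F_Q$, and $p\mathcal R$ is nilpotent, so every element outside $p\mathcal R$ is a unit.

For $\alpha\in\F_Q^*$, let $\tau(\alpha)=\tilde\alpha^{Q^k}$, where $\tilde\alpha\in\mathcal R$ is any lift of $\alpha$. This does not depend on the lift, because $u\equiv v \pmod{p^i}$ implies $u^p\equiv v^p\pmod{p^{i+1}}$ for $i\ge1$. It follows that $\tau$ is multiplicative and that $\tau(\alpha)^{Q-1}=1$. Moreover, $\tau(\alpha)$ is itself a lift of $\alpha$.

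Consider $\sum_\alpha\tau(\alpha)^d$ for an integer $d$ with $|d|\le D$. If $d=0$, then the sum is the unit $Q-1$. Otherwise, let $\beta$ generate $\F_Q^*$. The sum is unchanged when it is multiplied by $\tau(\beta)^d$. Also $\tau(\beta)^d-1$ is a unit, because $0<|d|<Q-1$. So the sum is $0$. Applying this to each variable of each monomial of $A$ gives the following identity in $\mathcal R$, where $\tau$ acts on each coordinate:
\[
[\mu]A=\sum_{a\in(\F_Q^*)^\nu}(Q-1)^{-\nu}\,A(\tau(a))\,\mu(\tau(a))^{-1}.
\]
Each term can be evaluated in polynomial time, since $\mu(\tau(a))^{-1}=\mu(\tau(a))^{Q-2}$. Write the term for $a$ in the basis $1,X,\dots,X^{f-1}$, and let $c(a)\in\{0,\dots,p^k-1\}$ be its first coordinate. Taking the first coordinate of both sides proves the congruence.
\end{proof}

\paragraph{Merging the sums.}
We now combine the two previous lemmas.

\begin{lem}
\label{lem:window}
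Let $S$ be a coefficient sum. Given $I$, and $j$ and $q$ in binary, a window of $S(I)$ at position $j$ with modulus $q$ can be computed in deterministic polynomial time with a \PP{} oracle.
\end{lem}

\begin{proof}
Write $S=S(I)=\sum_y[\mu_y]A_y$, with $|S|\le2^K$. Apply Lemma~\ref{lem:integral} with $N=K+5$, using a new variable $x$. Then
\begin{equation}
\label{eq:approx}
\Bigl|\frac{S}{2^j}-S\int_0^1\Lambda\Bigr|\le\frac1{32}.
\end{equation}
Let $D$ be a bound on $\deg\Lambda$ with polynomially many bits. For $0\le i\le D$, put $m_i=q(i+1)$ and $B_{y,i}=[\mu_yx^i](A_y\Lambda)$. Integrating term by term gives
\[
\frac Sq\int_0^1\Lambda=\sum_y\sum_{i=0}^D\frac{B_{y,i}}{m_i}.
\]

For each prime $p$ that divides $m_i$, let $m_{i,p}$ be the largest power of $p$ dividing $m_i$. Let $u_{i,p}$ be the least positive inverse of $m_i/m_{i,p}$ modulo $m_{i,p}$. The Chinese remainder theorem gives $\sum_pu_{i,p}\,m_i/m_{i,p}\equiv1\pmod{m_i}$, that is,
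\[
\frac1{m_i}\equiv\sum_{p\mid m_i}\frac{u_{i,p}}{m_{i,p}}\pmod1 .
\]
Lemma~\ref{lem:extract} gives integers $c_{y,i,p}(a)$ whose sum over $a$ is congruent to $B_{y,i}$ modulo $m_{i,p}$. Since $B_{y,i}$ and $u_{i,p}$ are integers, we conclude that
\begin{equation}
\label{eq:merged}
\frac Sq\int_0^1\Lambda\;\equiv\sum_{(y,i,p,a)}\frac{u_{i,p}\,c_{y,i,p}(a)}{m_{i,p}}\pmod1 .
\end{equation}

The tuples $(y,i,p,a)$ can be encoded with a polynomial number $r$ of bits, and they can be recognised in polynomial time. Each term of~\eqref{eq:merged} is a non-negative rational that is computable in polynomial time with an \NP{} oracle. Round each term down to a multiple of $2^{-r}/(20q)$. By Lemma~\ref{lem:toda}, the sum $\sigma$ of the rounded terms can be computed exactly in polynomial time with a \PP{} oracle.

The total rounding error is at most $1/(20q)$. So by~\eqref{eq:approx} and~\eqref{eq:merged}, the number $q\sigma$ is within $1/20+1/32<1/10$ of $S/2^j$ modulo $q$. It is the required window.
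\end{proof}

\subsection{From windows to signs and bits}

\paragraph{Overview.}
The sign of $Z$ is visible in a window placed at its leading bit, and we look for this position by binary search. The danger is that $Z/2^j$ may be close to a non-zero multiple of $q$, so that position $j$ wrongly appears to lie above the leading bit. For a random prime $q$, it is likely that this happens at no position at all.

\begin{lem}
\label{lem:sign}
Suppose that we are given $K$ in binary, and a deterministic oracle that returns windows of an integer $Z$ with $|Z|\le2^K$, at positions $0,\dots,K+2$ and with any modulus. Then we can decide whether $Z$ is positive, zero, or negative in randomised polynomial time with bounded error. We can also do so in deterministic polynomial time using \NP{} queries relative to that oracle.
\end{lem}

\begin{proof}
Call a prime \emph{bad} if it divides a non-zero integer that is within distance $1$ of $Z/2^j$ for some $j\in\{0,\dots,K+2\}$. There are at most $3(K+3)$ such integers, and each has at most $K+1$ prime factors. So at most $3(K+3)^2$ primes are bad.

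Let $\mathcal Q$ be the set of primes between $11$ and $(K+c)^3$. By Chebyshev's bound, if $c$ is a large enough absolute constant, then at most one tenth of $\mathcal Q$ is bad. Choose $q\in\mathcal Q$ uniformly by rejection sampling. Polynomially many trials succeed with probability at least $9/10$.

Let $w_j$ be the window at position $j$ with modulus $q$, reduced into $[-q/2,q/2)$. So $|Z/2^j-w_j-qm|\le1/10$ for some integer $m$. We use two facts.
\begin{enumerate}
\item[(a)] If $|Z/2^j|\le2$, then $|Z/2^j-w_j|\le1/10$. This is because $|qm|\le2+q/2+1/10<q$, so $m=0$.
\item[(b)] If $q$ is not bad and $|w_j|\le1/2$, then $|Z/2^j|\le3/5$. This is because $qm$ is within $3/5$ of $Z/2^j$ and is divisible by $q$, so $m=0$.
\end{enumerate}

Suppose that $q$ is not bad, and call $j$ \emph{high} if $|w_j|\le1/2$. Position $K+2$ is high by~(a). If position $0$ is high, then $Z=0$ by~(b). Otherwise, we repeatedly bisect an interval whose upper end is high and whose lower end is not. This does not require the high positions to form an interval. After $O(\log(K+2))$ queries, it finds a position $j$ that is not high such that $j+1$ is high. By~(b) we have $|Z/2^j|\le6/5$. So~(a) applies at $j$, and since $|w_j|>1/2$, the sign of $Z$ is the sign of $w_j$.

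For the deterministic algorithm, call $j$ high if $|w_j|\le1/2$ for \emph{every} $q\in\mathcal Q$. One \NP{} query decides this. Position $K+2$ is still high, and every high position satisfies $|Z/2^j|\le3/5$, since some prime in $\mathcal Q$ is not bad. So the same search either shows that $Z=0$, or finds $j$ with $2/5<|Z/2^j|\le6/5$. In the second case, by~(a), the window with $q=11$ gives the sign.
\end{proof}

\begin{thm}
\label{thm:sign}
Let $S$ be a coefficient sum. Given $I$, and $k\ge0$ in binary, the sign of $S(I)$ and the parity of $\lfloor S(I)/2^k\rfloor$ can be determined in \BPPPP{} and in \PNPPP.
\end{thm}

\begin{proof}
For the sign, combine Lemmas~\ref{lem:window} and~\ref{lem:sign}.

For the parity, write $S=S(I)$, and compute a window $w\in[-1/2,1/2)$ of $S$ at position $k$ with modulus $1$. Let $Y$ be the unique integer with $|S/2^k-w-Y|\le1/10$. If $w'$ is a window of $S$ at position $k$ with modulus $q$, then $w'-w$ is within $1/5$ of an integer that is congruent to $Y$ modulo $q$. So we can compute $Y\bmod q$ for any $q$.

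Put $Z=S-2^kY$, so that $|Z|<2^k$. For $j\le k$, we obtain a window of $Z$ by subtracting $(2^{k-j}Y)\bmod q$ from a window of $S$. For $j\in\{k+1,k+2\}$, the number $w/2^{j-k}$ is a window of $Z$ for every modulus. So Lemma~\ref{lem:sign}, with $K=k$, gives the sign of $Z$. Finally, $\lfloor S/2^k\rfloor$ equals $Y$ if $Z\ge0$ and $Y-1$ otherwise, and we know $Y\bmod2$.
\end{proof}

\section{Stochastic Arrival}
\label{sec:arrival}

\subsection{Containment in \BPPPP}

The two previous sections together give our main result.

\begin{thm}
\label{thm:main}
For explicit and succinct systems, \SA{} is in \BPPPP{} and in \PNPPP. The same holds for deciding whether $\val\ge\theta$, and whether $\val=\theta$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:trunc}, we have $\val>\theta$ if and only if $b^T(\win_T-\theta)>0$. Likewise, $\val<\theta$ if and only if $b^T(\lose_T-1+\theta)>0$. Both integers are coefficient sums by Theorem~\ref{thm:sum}, so Theorem~\ref{thm:sign} finds their signs.
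\end{proof}

\subsection{Hardness for \PP{} and $\PT^{\NP}$}

One might hope to improve the upper bound to \PP. We show that this would imply $\PT^{\NP}\subseteq\PP$, which is false relative to an oracle~\cite{Bei94}. Our construction also recovers Webster's \PP-hardness result~\cite{Web22}. Its control vertex and counters follow those in the one-player constructions of~\cite{FGMS21}.

\paragraph{Overview.}
Let $\phi$ be a CNF formula with variables $x_0,\dots,x_{n-1}$ and $m$ clauses. We build a \emph{tester} that tosses $m+1$ coins for each variable. It accepts if the coins of each variable all agree, and the resulting assignment satisfies $\phi$. In all other cases it sends the token to a vertex called \emph{draw}, which moves to the target or to a losing sink with probability $1/2$ each. Optional \emph{tolls} give the assignments very different weights.

\paragraph{The tester.}
The token enters at the control vertex. All vertices except the $R_i$ are switching.
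\begin{itemize}
\item The \emph{control} vertex sends the token $m+1$ times to each of $R_0,\dots,R_{n-1}$, and then to draw.
\item The random vertex $R_i$ moves to the literal vertices $x_i$ and $\lnot x_i$ with probability $1/2$ each.
\item A \emph{literal} vertex has an order of length $m+1$. For $j\le m$, entry $j$ leads to the vertex of clause $j$ if the literal occurs in that clause, and to control otherwise. The last entry leads to the tally.
\item A \emph{clause} vertex sends the token to the tally once, and then to control $2n$ times.
\item The \emph{tally} sends the token to control $n+m-1$ times, and then accepts.
\end{itemize}

\paragraph{The tolls.}
When tolls are used, the last entry of $\lnot x_i$ leads to a new fair coin instead of the tally. Tails leads to draw. Heads leads into a chain of $i$ switching vertices that ends at the tally. Each vertex of the chain first sends the token back to the coin, and then sends it onwards. The chain is a binary counter, so the token reaches the tally exactly when it sees $2^i$ heads in a row.

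Define the \emph{weight} of an assignment $\alpha\in\{0,1\}^n$ to be $1$ without tolls, and $\prod_{i:\alpha_i=0}2^{-2^i}$ with tolls. Let $W(\phi)$ be the total weight of the satisfying assignments.

\begin{lem}
\label{lem:tester}
The tester accepts with probability $2^{-n(m+1)}W(\phi)$, and otherwise reaches draw.
\end{lem}

\begin{proof}
After each departure from control, the token returns to control, is accepted, or reaches draw. So it leaves the tester within one round of the control vertex. In this time a literal vertex is visited at most $m+1$ times, and a clause vertex at most $2n$ times.

Hence each clause sends the token to the tally at most once. Each variable also does so at most once, and this requires that all of its $m+1$ coins agree and that its toll, if any, is passed. Acceptance needs all $n+m$ of these visits. When the coins agree with an assignment $\alpha$, only the true literals are visited, so the clause vertices that they reach are those of the clauses satisfied by $\alpha$. Finally, the probability that the coins agree with $\alpha$ and that all tolls are passed is $2^{-n(m+1)}$ times the weight of $\alpha$.
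\end{proof}

\begin{thm}
\label{thm:hard}
For explicit systems and $\theta=1/2$, \SA{} is hard for both \PP{} and $\PT^{\NP}$ under polynomial-time many-one reductions.
\end{thm}

\begin{proof}
Take CNF formulas $\phi^+$ and $\phi^-$, each with $n$ variables and $m$ clauses. The start vertex tosses a fair coin to choose between their testers. Acceptance by the first leads to the target, and acceptance by the second leads to a losing sink. By Lemma~\ref{lem:tester},
\[
\val=\tfrac12+2^{-n(m+1)-2}\bigl(W(\phi^+)-W(\phi^-)\bigr).
\]

Without tolls, $\val>1/2$ says that $\phi^+$ has more satisfying assignments than $\phi^-$, and deciding this is \PP-complete. Any two formulas can be padded to the same $n$ and $m$ by adding forced variables and repeating clauses.

With tolls, take $\phi^+=\phi\land x_0$ and $\phi^-=\phi\land\lnot x_0$. Read an assignment as the number $\sum_i\alpha_i2^i$. The weights are distinct powers of two that increase with this number, so the largest satisfying assignment outweighs all the others together. Thus $\val>1/2$ if and only if $\phi$ is satisfiable and its largest satisfying assignment is odd. This problem is $\PT^{\NP}$-complete~\cite{Kre88}.
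\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:hard} give the following classification.

\begin{cor}
\SA{} is equivalent to \PP{} under randomised polynomial-time Turing reductions. It is not \PSPACE-hard unless $\PSPACE=\BPPPP=\PNPPP$, and it is not in \PP{} unless $\PT^{\NP}\subseteq\PP$.
\end{cor}

\section{Cost chains and arithmetic circuits}
\label{sec:other}

\subsection{The cost problem}

A \emph{cost chain} is a Markov chain that reaches its target almost surely, and whose edges carry non-negative integer costs written in binary. A \emph{cost formula} is a Boolean combination of conditions $x\le B$, with each $B$ in binary. The \emph{cost problem} asks whether the total cost of the play satisfies a given cost formula with probability at least $\theta$. Haase and Kiefer~\cite{HK15} showed that it is \PP-hard under Turing reductions.

\begin{thm}
\label{thm:cost}
The cost problem is in \BPPPP{} and in \PNPPP. Hence it is equivalent to \PP{} under randomised polynomial-time Turing reductions.
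\end{thm}

\begin{proof}
View the chain as a system with no switching vertices. Call a finite play winning if it ends at the target and its cost satisfies the formula, and losing otherwise. Let $B\ge0$ bound the constants in the formula.

Lemma~\ref{lem:trunc} still holds if we add the cost so far, capped at $B+1$, to the state. The only change is that $M$ is multiplied by $B+2$. The cost of a play is a linear function of its edge counts, so we can tell in polynomial time from its profile whether it is winning. Thus Theorem~\ref{thm:sum} still holds if we sum over the winning, respectively losing, true marked flows. Now apply Theorem~\ref{thm:sign}.
\end{proof}

\subsection{Integers given by circuits}

Let $N$ be the integer computed by a given arithmetic circuit without variables. \textsc{PosSLP} asks whether $N>0$. \textsc{BitSLP} asks for the $k$th bit of $|N|$, with $k$ in binary. The \emph{sum of square roots} problem asks whether $\sqrt{a_1}+\dots+\sqrt{a_n}\ge a_0$ for given positive integers. Allender et al.~\cite{ABKM09} showed that \textsc{BitSLP} is \SP-hard, and that the sum of square roots problem can be solved in polynomial time with a \textsc{PosSLP} oracle.

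\begin{thm}
\label{thm:slp}
\textsc{PosSLP}, \textsc{BitSLP}, and the sum of square roots problem are in \BPPPP{} and in \PNPPP. Hence \textsc{BitSLP} is equivalent to \SP{} under randomised polynomial-time Turing reductions.
\end{thm}

\begin{proof}
Both $N$ and $-N$ are coefficient sums with a single term. So Theorem~\ref{thm:sign} gives the sign of $N$, and then any bit of $|N|$. Both classes are closed under polynomial-time Turing reductions, which covers the sum of square roots problem.
\end{proof}

\section{Further work}
\label{sec:fw}

The most immediate question is whether \SA{} lies in $\PT^{\PP}$. It would be enough to find, deterministically, one prime that is not bad in the sense of Lemma~\ref{lem:sign}. The same obstacle is present in the known zero test for coefficients of circuits~\cite{FMM15}.

For \textsc{PosSLP} and the sum of square roots problem we have no matching lower bound, and we do not expect \BPPPP{} to be the final answer. Our algorithm can read a window at any position, whereas these problems only need the window at the leading bit.

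Webster also studied systems in which players act alongside the random and switching vertices. Our method does not cover them. A player can react to earlier coin tosses, so the choices at a random vertex can no longer be reordered freely. Are there natural classes of strategies for which plays can still be counted by their flows?

\end{document}
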